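# The Phillips–Toms conjecture for solvable groups and for actions with the uniform Rokhlin property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for free actions of any countably infinite amenable group, the uniform Rokhlin property implies dynamical comparison. We also prove that every free minimal action has the uniform Rokhlin property if the group is virtually solvable, is finitely generated of subexponential growth, or is a product of two infinite amenable groups. For minimal actions this gives $\operatorname{rc}(C(X)\rtimes G)\le\frac12\operatorname{mdim}(X,G)$ in all these cases. A recent lower bound of Elliott and Niu turns the inequality into an equality.

## 1. Introduction

Throughout, $G$ is a countably infinite amenable group. A *$G$-space* is a nonempty compact metrizable space with an action of $G$ by homeomorphisms.

Phillips [P] proved that $\operatorname{rc}(C(X)\rtimes\mathbb Z)\le 1+36\operatorname{mdim}(X,\mathbb Z)$ for minimal homeomorphisms. The Phillips–Toms conjecture predicts that
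$$\operatorname{rc}(C(X)\rtimes G)=\tfrac12\operatorname{mdim}(X,G)\tag{PT}$$
for every free minimal $G$-space.

### The best previous results

* Niu [N1] proved "$\le$" in (PT) under two hypotheses: the uniform Rokhlin property (URP) and Cuntz comparison of open sets. The second follows from dynamical comparison. He verified both hypotheses for $G=\mathbb Z^d$ [N2].
* After partial lower bounds by Hirshberg and Phillips [HP], a preprint of OpenAI [O] proved (PT) for $G=\mathbb Z$. Elliott and Niu [EN] extended "$\ge$" to all free minimal actions with URP. So (PT) holds under Niu's two hypotheses.
* Naryshkin [Na] proved URP and comparison for free actions with the marker property when all conjugacy classes of $G$ are finite. He posed the case of groups with an infinite conjugacy class as an open problem.
* Glasner and Liu [GL] proved comparison for all zero-dimensional $G$-spaces. They deduced almost finiteness for free actions with the *topological* small boundary property.

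Phillips's estimate has thus been made sharp for abelian groups, and what remains is to treat other groups. To my knowledge, (PT) was open even for the discrete Heisenberg group.

### New results

The first theorem removes one of Niu's two hypotheses, for all amenable groups.

**Theorem A.** *Every free $G$-space with URP has comparison. Every free $G$-space with the small boundary property is almost finite.*

The second theorem removes the other hypothesis for a large class of groups. Call a subgroup *almost normal* if it has finitely many conjugates.

**Theorem B.** *Every free minimal $G$-space has URP if one of the following holds.*

*(a) $G$ has infinite almost normal subgroups $N,N'$, possibly equal, such that each element of $N$ commutes with a finite index subgroup of $N'$.*

*(b) $G$ has an infinite almost normal subgroup that is finitely generated and has subexponential growth.*

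*(c) Every topologically free minimal $G$-space is essentially free for every invariant probability measure. (Such groups are called non-allosteric [J].)*

*In cases (a) and (b), minimality can be weakened to the marker property.*

Condition (a) holds for the following amenable groups.

* Groups with an infinite solvable almost normal subgroup, and in particular **all infinite virtually solvable groups**. Take $N=N'$ to be the last infinite term of the derived series of that subgroup. Its commutator subgroup is finite, so its conjugacy classes are finite.
* Direct products of any two infinite amenable groups.
* Amenable weakly branch groups. Take the rigid stabilizers of two distinct vertices on the same level.

**Theorem C.** *Let $X$ be a free minimal $G$-space. Suppose that $X$ has URP, or that $G$ satisfies (a), (b) or (c). Then*
$$\operatorname{rc}(C(X)\rtimes G)=\tfrac12\operatorname{mdim}(X,G)\quad\text{in }[0,\infty].$$
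*Moreover, $C(X)\rtimes G$ has stable rank one. It is $\mathcal Z$-stable if and only if $\operatorname{mdim}(X,G)=0$, and this holds if and only if $X$ has the small boundary property.*

*Proof, given Theorems A and B.* The action has URP and comparison. For a free minimal action with these two properties, the following are known; they are collected in [Na, Theorem 1.3].

* The inequality $\operatorname{rc}\le\frac12\operatorname{mdim}$ holds [N1].
* The crossed product has stable rank one [LN].
* Mean dimension zero is equivalent to the small boundary property, and it implies $\mathcal Z$-stability [N3].

By [EN, Theorem 1.2], a free minimal action with URP satisfies $\operatorname{rc}\ge\frac12\operatorname{mdim}$. Finally, $\mathcal Z$-stability gives $\operatorname{rc}=0$ by [R], and hence $\operatorname{mdim}=0$. ∎

The small boundary property implies URP [KS]. So, for every $G$, a free minimal action with the small boundary property has a $\mathcal Z$-stable crossed product, as Kerr and Szabó expected.

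Theorems A and B and the upper bound in Theorem C do not depend on the preprints [O] and [EN]. We do not prove (PT) for all amenable groups. By Theorem C, it would now suffice to prove URP.

### Method and credit

We work in factors generated by finitely many functions with small supports. In such a factor, the boundaries of any number of open sets can be packed together into one copy of those supports. Section 3 uses this to divide a subequivalence by $2^h$ with an error independent of $h$. Sections 4 and 5 construct such factors on which the action is nearly free.

Staggering boundaries, and reducing the number of colours before applying a local rule, are ideas from [Na]. The implication $3a\le2b\Rightarrow a\le b$, and its use to absorb a remainder having many disjoint copies, are due to [GL] in dimension zero. We prove the versions we need from scratch. The polynomial colour reduction in Lemma 4.1 follows Linial [Li].

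## 2. Preliminaries

### Measures and castles

Write $[n]=\{1,\dots,n\}$. On a $G$-space, $\mu$ always denotes an invariant probability measure. For a Borel set $A$, put $\operatorname{cap}(A)=\sup_\mu\mu(A)$. For closed sets this is the orbit capacity. A nonempty finite set $S\subset G$ is *$(K,\varepsilon)$-invariant* if $|kS\,\triangle\, S|<\varepsilon|S|$ for all $k\in K$.

We use three standard facts.

**(F1)** If closed sets $A_n$ decrease to $A$, then $\operatorname{cap}(A_n)\to\operatorname{cap}(A)$. In particular, a closed set has open neighbourhoods of nearly the same capacity.

**(F2)** Let $f$ be bounded and lower semicontinuous, with $\int f\,d\mu>0$ for all $\mu$. Then there are a finite set $K$ and $\varepsilon\in(0,1)$ such that $\sum_{s\in S}f(sx)\ge\varepsilon|S|$ for all $x$ and all $(K,\varepsilon)$-invariant $S$.

**(F3)** Invariant measures lift along factor maps. Hence taking preimages preserves capacity.

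The first two follow by taking weak* limits, and the third follows from amenability.

For finite $L\subset G$, a set $V$ is *$L$-free* if the sets $gV$, $g\in L$, are pairwise disjoint. We call $V$ *$k$-free* if $V\cap kV=\varnothing$. The *marker property* for $X$ means that for every finite $L$ there is an open $L$-free set $U$ with $GU=X$. Free minimal actions have this property.

A *castle* is a finite family $(S_i,V_i)$ of finite *shapes* $S_i\subset G$ and open *bases* $V_i$ such that the *levels* $sV_i$, $s\in S_i$, are pairwise disjoint. Its *remainder* is the complement of the union of the levels.

The action has *URP* if, for every finite $K$ and $\varepsilon>0$, there is a castle with $(K,\varepsilon)$-invariant shapes whose remainder has capacity less than $\varepsilon$. By [KS], a free action has the small boundary property if and only if such castles exist with levels of arbitrarily small diameter. In particular, free zero-dimensional $G$-spaces have URP. By (F1), the bases may then be taken clopen.

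### Subequivalence

Let $Y$ be a $G$-space. We consider subsets of $Y\times\mathbb N$ that meet only finitely many *sheets* $Y\times\{j\}$. An *elementary map* is a map $(y,j)\mapsto(gy,j')$ between two sheets. We write $A\oplus B$ for the union of copies of $A$ and $B$ on separate sheets, and $nA$ for the sum of $n$ copies of $A$. Measures are summed over sheets.

For compact $A$ and open $B$, write $A\prec B$ if $A$ is a finite union of compact pieces that can be moved by elementary maps onto pairwise disjoint subsets of $B$. The pieces can be thickened. So this agrees with the usual definition by open covers, and $A$ can always be replaced by some compact neighbourhood of $A$. Subequivalences can be added, composed, and pulled back along factor maps.

The action has *comparison* if $A\prec B$ whenever $A\subset Y$ is closed, $B\subset Y$ is open, and $\mu(A)<\mu(B)$ for all $\mu$. It is *almost finite* if for all $K,\varepsilon$ there are castles with $(K,\varepsilon)$-invariant shapes and arbitrarily small levels whose remainder $R$ satisfies
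$$R\prec\bigoplus_i\lfloor\varepsilon|S_i|\rfloor V_i.\tag{2.1}$$

The next lemma is a version of [Na, Corollary 3.13].

**Lemma 2.1.** *Let $A_i\subset Y$ be finitely many closed sets and $B_j\subset Y$ finitely many open sets. If $\sum 1_{A_i}\le\sum 1_{B_j}$, then $\bigoplus A_i\prec\bigoplus B_j$.*

*Proof.* This is clear if both families are decreasing. Any finite family can be made decreasing by repeatedly replacing two members by their union and intersection. This does not change the sum of the indicators. It therefore suffices to show that one replacement can be undone on either side.

On the left, replace $A_1\cap A_2$ by a small compact neighbourhood $C$. The pieces $A_1$, $A_2\setminus\operatorname{int}C$ and $A_2\cap C$ fit disjointly into $(A_1\cup A_2)\oplus C$.

On the right, let $C\subset B_1\cup B_2$ and $C'\subset B_1\cap B_2$ be compact. Write $C$ as the union of a compact subset of $B_1$ and a compact subset of $B_2\setminus C'$. This shows that $C\oplus C'\prec B_1\oplus B_2$. ∎

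### Codes

A *code* on a $G$-space $X$ is a finite tuple $\varphi=(\varphi_1,\dots,\varphi_r)$ of continuous functions $X\to[0,1]$. It defines a factor map
$$\pi_\varphi:X\to Y_\varphi\subset[0,1]^{[r]\times G},\qquad \pi_\varphi(x)=(\varphi_i(gx))_{i,g}.$$
The action on $Y_\varphi$ need not be free. We also regard the $\varphi_i$ as functions on $Y_\varphi$, and put
$$P_\varphi=\bigoplus_{i=1}^r\{y\in Y_\varphi:\varphi_i(y)>0\},\qquad \operatorname{cost}(\varphi)=\sup_\mu\mu(P_\varphi).$$

**Lemma 2.2.** *Let $C_s\subset V_s\subset Y_\varphi$ be finitely many pairs, with $C_s$ closed and $V_s$ open. There are open sets $W_s$ with $C_s\subset W_s\subset\overline{W_s}\subset V_s$ and*
$$\bigoplus_s\partial W_s\prec P_\varphi .$$
*In particular, $\sum_s\mu(\partial W_s)\le\operatorname{cost}(\varphi)$ for every $\mu$.*

*Proof.* Cover each $C_s$ by finitely many boxes, each defined by finitely many inequalities $t<\varphi_i(gy)<t'$. Choose them so that slightly larger closed boxes still lie in $V_s$. Move all endpoints slightly outwards so that they are nonzero and pairwise distinct, over all inequalities, all boxes and all $s$. Let $W_s$ be the union of the boxes belonging to $s$.

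The set $\partial W_s$ is covered by the compact sets $\{y:\varphi_i(gy)=t\}$, one for each endpoint belonging to $s$. Translation by $g$ moves such a set onto $\{\varphi_i=t\}$, which we place in the $i$-th summand of $P_\varphi$. The endpoints are distinct, so the images are pairwise disjoint. ∎

## 3. Proof of Theorem A

Until the end of Proposition 3.3, fix $Y=Y_\varphi$ and $P=P_\varphi$. Assume that the translates of the sets $\{\varphi_i>0\}$ cover $Y$. Then $Y\prec n_0P$ for some $n_0$. The letters $A$ and $B$ denote a compact and an open subset of $Y\times\mathbb N$, each on finitely many sheets.

### The graph of a subequivalence

Suppose $dA\prec2B$, where $d\in\{2,3\}$ and $A\subset Y\times[n]$. For each $i\in[d]$ we then have a finite open cover $(V_{i,s})_s$ of $A$, elementary maps $\gamma_{i,s}$ and signs $\sigma_{i,s}$. All the sets $\gamma_{i,s}V_{i,s}\times\{\sigma_{i,s}\}$ are pairwise disjoint subsets of $B\times\{\pm\}$.

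By Lemma 2.2, we can shrink these covers to open covers $(W_{i,s})_s$ of $A$ with $\bigcup_{i,s}\partial W_{i,s}\prec P$. Choose a compact neighbourhood $E$ of this union with $E\prec P$, and put $A_0=A\setminus\operatorname{int}E$. Thus
$$A\subset A_0\cup E,\qquad E\prec P.\tag{3.1}$$

Each $W_{i,s}\cap A_0$ is clopen in $A_0$. For $(a,i)\in A_0\times[d]$, take the first $s$ with $a\in W_{i,s}$, and put $b(a,i)=\gamma_{i,s}(a)$ and $\sigma(a,i)=\sigma_{i,s}$. This defines a continuous injection
$$(b,\sigma):A_0\times[d]\longrightarrow B\times\{\pm\}.$$

Call $(a,i)$ a *half-edge* at the vertex $a$, with *index* $i$. Two distinct half-edges are *partners* if they have the same image under $b$. A half-edge has at most one partner, and partners have opposite signs. We call a closed set $Z\subset A_0$

* *matchable* if some compact set $M\subset Z\times[d]$ projects onto $Z$ and contains no pair of partners;
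* *saturated* if every half-edge over $Z$ has a partner over $Z$.

If $Z$ is matchable, then $Z\prec B$, because $b$ is injective on $M$ and locally elementary. Closed subsets of matchable sets are matchable.

**Lemma 3.1.** *Every non-matchable closed set contains a minimal non-matchable closed set. Every such minimal set is saturated.*

*Proof.* Suppose $M$ witnesses that $Z$ is matchable. The positive and negative parts of $M$ have disjoint compact images under $b$. Hence some compact neighbourhood of $M$ contains no pair of partners, and so a neighbourhood of $Z$ in $A_0$ is matchable. It follows that the intersection of a chain of non-matchable closed sets is non-matchable. Zorn's lemma gives the first assertion.

Let $Z$ be minimal, and suppose that $(a,i)$, with $a\in Z$, has no partner over $Z$. By compactness, the same holds for $(a',i)$ for all $a'$ in some closed neighbourhood $C$ of $a$ in $Z$. By minimality, $Z\setminus\operatorname{int}_ZC$ has a witness $M$. Then $M\cup(C\times\{i\})$ is a witness for $Z$, a contradiction. ∎

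If $Z$ is saturated, the partner map $\iota$ is a continuous involution of $Z\times[d]$ that reverses signs. It is locally a composition of two of our elementary maps and their inverses. So there is a locally constant function $\kappa:Z\times[d]\to G$ with the following properties: $\kappa(\iota u)=\kappa(u)^{-1}$, and if $u$ has $Y$-coordinate $y$, then $\iota u$ has $Y$-coordinate $\kappa(u)y$.

### Division with bounded error

**Lemma 3.2.**

1. *If $3A\prec2B$, then $A\prec B\oplus P$.*
2. *If $R$ is compact and $3^hR\prec2^hP$ for some $h$, then $R\prec3P$.*
3. *If $2A\prec2B$, then $A\prec B\oplus4P$.*

*Proof of (1).* Take $d=3$. By (3.1), it suffices to show that $A_0$ is matchable. Otherwise let $Z$ be a minimal non-matchable closed subset. It is saturated.

Let $Q$ be the space of connected components of $Z$. It is compact, Hausdorff and zero-dimensional. The involution $\iota$ descends to $Q\times[3]$, where it has no fixed point because it reverses signs. Let $T_i(q)$ be the vertex of $\iota(q,i)$. Each $T_i:Q\to Q$ is continuous and open.

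A word $(i_1,\dots,i_l)$ and a point $q$ determine a walk $q_0=q$, $q_j=T_{i_j}q_{j-1}$. Call the walk *reduced* if no step leaves by the half-edge through which the preceding step arrived. We use the same terminology in $Z$. For a fixed word, being reduced is a clopen condition on the starting point.

*Case 1: some nonempty word gives a closed reduced walk from every point of a nonempty open set $C\subset Q$.*

Choose the word and $C$ with $l$ minimal. For $0\le j<j'<l$, the relatively closed set $\{q\in C:q_j=q_{j'}\}$ has empty interior. Otherwise, since $q\mapsto q_j$ is open, a shorter word would have the same property. We can therefore shrink $C$ to a nonempty clopen set for which the clopen sets
$$C_j=\{q_j:q\in C\},\qquad 0\le j<l,$$
are pairwise disjoint. Put $M_0=\bigcup_{j<l}C_j\times\{i_{j+1}\}$.

The partner of each element of $M_0$ lies over $\bigcup_jC_j$, and we claim that it is not in $M_0$. For all but the last step of a walk, this follows from reducedness. Failure at the last step would mean $\iota(q_0,i_1)=(q_{l-1},i_l)$. For $l=1$ this gives a fixed point of $\iota$. For $l=2$ it contradicts reducedness. For $l\ge3$ it contradicts $q_1\ne q_{l-1}$.

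Let $Z_1\subset Z$ be the preimage of $\bigcup_jC_j$. By minimality, the proper closed subset $Z\setminus Z_1$ has a witness. Adding the preimage of $M_0$ gives a witness for $Z$, a contradiction.

*Case 2: there is no such word.*

Form a 3-regular graph on $Z\times G$ by pairing the half-edge $(u,g)$ with $(\iota u,\kappa(u)g)$. Define the *position* of a vertex $((y,j),g)$ to be $(j,g)\in[n]\times G$.

No nonempty reduced walk begins and ends at the same position. Indeed, along such a walk the product of the values of $\kappa$ would be $e$, and the first and last sheets would agree. The same would hold for all starting points in a nonempty clopen subset of $Z$. All those walks would be closed and reduced, putting us in Case 1.

Thus every component of the graph is a tree whose vertices have distinct positions.

The function $\kappa$ takes finitely many values. By amenability, there is a nonempty finite set $F\subset G$ with
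$$|\{g\in F:\kappa(u)g\notin F\}|<|F|/3\quad\text{for every half-edge }u.$$
The components of the induced graph on $Z\times F$ are trees with at most $n|F|$ vertices. Fix a linear order on $[n]\times F$. Root each tree at its vertex of least position, and orient its edges away from the root. For $g\in F$, put
$$f(u,g)=\begin{cases}0&\text{if }\kappa(u)g\notin F,\\ 1&\text{if $(u,g)$ is the initial half of an oriented edge},\\ -1&\text{if $(u,g)$ is the terminal half of an oriented edge}.\end{cases}$$
This function is locally constant, because it is determined by the positions and indices seen along walks of bounded length.

Put $\bar f(u)=\sum_{g\in F}f(u,g)$. Then $\bar f(\iota u)=-\bar f(u)$. At each vertex $(a,g)$, at most one half-edge has value $-1$. If $z$ half-edges there have value $0$, the three values therefore sum to at least $1-z$. Summing over $g\in F$ gives
$$\sum_{i=1}^3\bar f(a,i)>|F|-3\cdot\frac{|F|}{3}=0.$$
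So the clopen set $\{\bar f>0\}$ is a witness for $Z$, again a contradiction.

*Proof of (2).* For $j\ge1$, part (1) shows that
$$3^jR\prec 2^jP\oplus2P=2(2^{j-1}P\oplus P)\quad\Longrightarrow\quad 3^{j-1}R\prec2^{j-1}P\oplus2P.$$
Apply this for $j=h,\dots,1$.

*Proof of (3).* Take $d=2$. Let $Z_0$ be the closure of the union of all saturated subsets of $A_0$. By compactness, $Z_0$ is saturated. On $Z_0\times[2]$, let $\tau$ exchange the two indices, and put $T=\tau\iota$. Then $\tau T=\iota$ and $\tau T\tau=T^{-1}$. Let $\lambda(u)$ be the pair consisting of the index and the sign of $u$. Call $(\lambda(T^ju))_{j\in\mathbb Z}$ the *itinerary* of $u$.

Choose $h$ with $2^h\ge2nn_0$, and put $\ell=3^h$. Krieger's marker lemma [LM, §10.1] gives a clopen subset $\Omega$ of the full shift with two properties:

* the translates of $\Omega$ by $0,\dots,\ell-1$ are pairwise disjoint;
* every sequence whose orbit misses $\Omega$ is periodic with period less than $\ell$.

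Let $R_0$ be the set of half-edges with itinerary in $\Omega$, and let $R\subset Z_0$ be its projection. The compact sets $T^jR_0$, $0\le j<\ell$, are disjoint, and $T$ is locally elementary. Hence
$$3^hR\prec2nY\prec2^hP.$$
By (2), $R$ has a compact neighbourhood $R'$ with $R'\prec3P$.

By (3.1), it remains to show that $A_0\setminus\operatorname{int}R'$ is matchable. By Lemma 3.1, it suffices to show that each of its saturated subsets $Z$ is matchable.

Such a set $Z$ lies in $Z_0\setminus R$. So all itineraries over $Z$ have period less than $\ell$, and there are only finitely many of them. Let $o(u)$ be the shift orbit of the itinerary of $u$. The function $o$ is locally constant and $T$-invariant on $Z\times[2]$.

We claim that $o(\tau u)\ne o(u)$. Otherwise there is $p\in\mathbb Z$ with
$$\lambda(\tau T^{-j}u)=\lambda(T^{j+p}u)\quad\text{for all }j.$$
If $p$ is even, take $j=-p/2$. If $p$ is odd, take $j=-(p+1)/2$. With $v=T^{j+p}u$, we get $\lambda(\tau v)=\lambda(v)$ in the first case and $\lambda(\iota v)=\lambda(v)$ in the second. Both are impossible, since $\tau$ changes the index and $\iota$ changes the sign.

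Order the values of $o$ linearly, and put $M=\{u:o(u)<o(\tau u)\}$. This set is clopen and projects onto $Z$. Since $o(\iota u)=o(\tau u)$ and $o(\tau\iota u)=o(u)$, it contains no pair of partners. ∎

**Proposition 3.3.** *If $\mu(A)<\mu(B)$ for every $\mu$, then $A\prec B\oplus8P$.*

*Proof.* Let $f(y)$ be the number of points of $B$ over $y$ minus the number of points of $A$ over $y$. By (F2), there is a finite set $F$ with $\sum_{g\in F}f(gy)\ge1$ for all $y$.

Repeat the list $F$ many times and append fewer than $|F|$ further elements. Since $f$ is bounded, this produces a list $g_1,\dots,g_{2^h}$ with $\sum_jf(g_jy)\ge0$ for all $y$. Lemma 2.1 gives $\bigoplus_jg_j^{-1}A\prec\bigoplus_jg_j^{-1}B$, so $2^hA\prec2^hB$.

For $j\ge1$, Lemma 3.2(3) shows that
$$2^jA\prec2^jB\oplus8P=2(2^{j-1}B\oplus4P)\quad\Longrightarrow\quad2^{j-1}A\prec2^{j-1}B\oplus8P.$$
Apply this for $j=h,\dots,1$. ∎

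### Proof of Theorem A

Let $X$ be a free $G$-space with URP, let $K\subset G$ be finite, and let $0<\varepsilon<1$. Choose a castle $(S_i,V_i)$ with $(K,\varepsilon)$-invariant shapes such that $|S_i|\ge18/\varepsilon$ and the remainder $R$ has capacity less than $\varepsilon/4$. The size condition can be met because $G$ is infinite, so sufficiently invariant sets are large. Put $m_i=\lfloor\varepsilon|S_i|\rfloor$.

We first show that every such castle satisfies (2.1). The point is that the remainder is determined by the bases.

Choose a code with $\{\varphi_i>0\}=V_i$. The castle is pulled back from a castle in $Y_\varphi$, for which we keep the same notation, and $P_\varphi=\bigoplus_iV_i$. Every invariant measure gives positive mass to $\bigcup_iV_i$. So the closed invariant set $Y_\varphi\setminus G\bigcup_iV_i$ is empty, and Proposition 3.3 applies.

For $B=\bigoplus_i(m_i-8)V_i$ and every $\mu$, we have
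$$\mu(B)\ge\frac\varepsilon2\sum_i|S_i|\mu(V_i)>\frac\varepsilon4>\mu(R).$$
Hence $R\prec B\oplus8P_\varphi=\bigoplus_im_iV_i$. Pulling back to $X$ gives (2.1).

If $X$ has the small boundary property, the castle can be chosen with arbitrarily small levels. So $X$ is then almost finite.

We now deduce comparison, as in [Na, Theorem 3.20]. Let $A\subset X$ be closed and $B\subset X$ open, with $\mu(A)<\mu(B)$ for all $\mu$. Take $K,\varepsilon$ from (F2) for $1_B-1_A$, and take a castle as above.

Some compact neighbourhood $R'$ of $R$ also satisfies (2.1). Choose compact sets $C_i\subset V_i$ so large that $X=R'\cup\bigcup_iS_iC_i$ and the pieces of $R'$ are moved into $\bigoplus_im_iC_i$. By the choice of $K,\varepsilon$ and Lemma 2.1,
$$m_iC_i\oplus\bigoplus_{s\in S_i}(C_i\cap s^{-1}A)\ \prec\ \bigoplus_{s\in S_i}(V_i\cap s^{-1}B).$$
Sum over $i$. The set $A$ is a finite union of compact pieces that can be moved disjointly into the left side. The right side can be moved disjointly into $B$. Hence $A\prec B$. ∎

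## 4. A criterion for URP

Fix a $G$-space $X$. For a code $\varphi$ and $k\in G$, put
$$\operatorname{Fix}_\varphi(k)=\{x\in X:\pi_\varphi(kx)=\pi_\varphi(x)\}.$$
Call $k$ *removable* if for every $\varepsilon>0$ there is a code $\varphi$ with
$$\operatorname{cost}(\varphi)<\varepsilon\quad\text{and}\quad\operatorname{cap}(\operatorname{Fix}_\varphi(k))<\varepsilon.$$
Under concatenation of codes, cost is subadditive and the sets $\operatorname{Fix}_\varphi(k)$ are intersected. So finitely many removable elements can be handled by a single code.

We show that $X$ has URP if every $k\ne e$ is removable. Put $\Lambda_0=\{0,1,\dots,64\}$.

**Lemma 4.1.** *Let $\operatorname{cost}(\varphi)<\delta$, let $k\in G$, and let $E\subset Y_\varphi$ be a closed set containing no fixed point of $k$. There is a Borel map $c:Y_\varphi\to\Lambda_0$, locally constant off a closed set of capacity at most $\delta$, such that*
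$$\operatorname{cap}\{y\in E:c(ky)=c(y)\}\le\delta.$$

*Proof.* By compactness, $E$ is covered by $8^j$ open $k$-free sets for some $j\ge2$, where empty sets are allowed. Suppose $j\ge3$. We show that $8^{j-1}$ sets suffice after an open set of capacity less than $2^{2-j}\delta$ is deleted from $E$.

Put $q=2^j$. By Lemma 2.2, $E$ has an open cover $W_1,\dots,W_{q^3}$ with $k$-free closures and with $\sum_s\mu(\partial W_s)\le\delta$ for all $\mu$. The closed sets
$$C_s=\overline{W_s}\setminus\bigcup_{t<s}W_t$$
also cover $E$. A point lying in $m$ of them lies in at least $m-1$ of the boundaries $\partial W_s$. So the closed set $L$ of points lying in at least $q/2$ of the $C_s$ satisfies
$$\operatorname{cap}(L)\le\frac{\delta}{q/2-1}<2^{2-j}\delta.$$
Delete from $E$ an open neighbourhood of $k^{-1}L$ of capacity less than $2^{2-j}\delta$, and call the result $E'$.

Identify the indices $s$ with the polynomials of degree at most two over $\mathbb F_q$. Their graphs $\Gamma_s\subset\mathbb F_q^2$ have $q$ points each, and distinct graphs share at most two points. For $a\in\mathbb F_q^2$, put
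$$D_a=\bigcup\{C_s:a\in\Gamma_s\}.$$
Let $y\in E'\cap C_s$. Then $ky$ lies in fewer than $q/2$ of the sets $C_t$, all with $t\ne s$. The corresponding graphs do not cover $\Gamma_s$. Hence $ky\notin D_a$ for some $a\in\Gamma_s$.

By compactness of each $E'\cap C_s$, there is therefore $\eta>0$ such that the open sets
$$\{y:\operatorname{dist}(y,D_a)<\eta<\operatorname{dist}(ky,D_a)\},\qquad a\in\mathbb F_q^2,$$
cover $E'$. They are $k$-free, and there are $4^j\le8^{j-1}$ of them.

Iterating, we delete a set of capacity at most $\delta\sum_{j\ge3}2^{2-j}=\delta$ and cover the remaining closed set by 64 open $k$-free sets. By Lemma 2.2, we may assume that the union of their boundaries has capacity at most $\delta$. Let $c(y)$ be the index of the first of them containing $y$, or $0$ if there is none. ∎

A subgroup $N\le G$ acts on $\Lambda^N$ by $(h\xi)(g)=\xi(gh)$. For a map $c:Y\to\Lambda$ on a $G$-space, the map $\hat c(y)=(c(gy))_{g\in N}$ is $N$-equivariant.

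**Lemma 4.2.** *Let $\Lambda$ be finite, let $\Theta\subset\Lambda^N$ be clopen, and put $\Sigma=\bigcap_{g\in N}g\Theta$. Suppose the $N$-space $\Sigma$ has a clopen castle $(S_i,V_i)$ whose remainder has capacity less than $\varepsilon$. Then there is $\beta>0$ with the following property.*

*Let $Y$ be a $G$-space, and let $c:Y\to\Lambda$ be a Borel map that is locally constant off a closed set $D$. If $\operatorname{cap}(D)<\beta$ and $\operatorname{cap}\{y:\hat c(y)\notin\Theta\}<\beta$, then $Y$ has a castle with shapes $S_i$ whose remainder has capacity less than $2\varepsilon$.*

*Proof.* Choose clopen sets $\tilde V_i\subset\Lambda^N$ with $\tilde V_i\cap\Sigma=V_i$. Remove from $\tilde V_i$ all sets $\tilde V_i\cap s^{-1}s'\tilde V_{i'}$ with $s\in S_i$, $s'\in S_{i'}$ and $(i,s)\ne(i',s')$. These sets are clopen and miss $\Sigma$. We obtain a clopen castle in $\Lambda^N$ extending the given one. Let $\tilde R$ be its remainder.

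For small $\beta$, every $N$-invariant probability measure $\nu$ with $\nu(\Theta)>1-\beta$ satisfies $\nu(\tilde R)<\varepsilon$. Otherwise a weak* limit would be supported on $\Sigma$ and give $\tilde R$ mass at least $\varepsilon$. This applies in particular to $\nu=\hat c_*\mu$.

The sets $\tilde V_i$ depend only on the coordinates in some finite set $W\subset N$. So the sets $\hat c^{-1}(\tilde V_i)\setminus W^{-1}D$ are open, and they are the bases of a castle in $Y$. Its remainder has capacity at most $\varepsilon+\beta|W|\sum_i|S_i|$, which is less than $2\varepsilon$ for small $\beta$. ∎

**Proposition 4.3.** *If every $k\ne e$ is removable, then $X$ has URP.*

*Proof.* For $k\ne e$, put
$$\Sigma_k=\{\xi\in\Lambda_0^G:\xi(kg)\ne\xi(g)\text{ for all }g\}.$$
This is a nonempty subshift in which $k$ fixes no point. Hence $\prod_{k\ne e}\Sigma_k$ is a free zero-dimensional $G$-space. Given $K$ and $\varepsilon$, it has a clopen castle with $(K,\varepsilon)$-invariant shapes and remainder of capacity less than $\varepsilon$.

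This castle is pulled back from $\Sigma=\prod_{k\in J}\Sigma_k$ for some finite set $J$. Let $\beta$ be given by Lemma 4.2 for
$$N=G,\qquad\Lambda=\Lambda_0^J,\qquad\Theta=\{\xi:\xi_k(k)\ne\xi_k(e)\text{ for all }k\in J\}.$$

Choose $\delta>0$ with $2|J|\delta<\beta$. Choose a code with $\operatorname{cost}(\varphi)<\delta$ and $\operatorname{cap}(\operatorname{Fix}_\varphi(k))<\delta$ for all $k\in J$. In $Y_\varphi$, the fixed set of $k$ has an open neighbourhood of capacity less than $\delta$. Apply Lemma 4.1 to its complement to obtain $c_k$.

The map $c=(c_k)_{k\in J}$ satisfies the hypotheses of Lemma 4.2. Pull the resulting castle back to $X$. ∎

## 5. Proof of Theorem B

Let $X$ be a free $G$-space with the marker property. By Proposition 4.3, it suffices to show that every $k\ne e$ is removable.

Fix $k\ne e$. A partition of unity subordinate to a finite cover by open $k$-free sets gives a continuous map $\psi:X\to[0,1]^n$ with $\psi(kx)\ne\psi(x)$ for all $x$. For an open set $O\subset X$, choose a continuous $\chi:X\to[0,1]$ with $\{\chi>0\}=O$. The code $\varphi^O=(\chi,\chi\psi_1,\dots,\chi\psi_n)$ satisfies
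$$\operatorname{cost}(\varphi^O)\le(n+1)\operatorname{cap}(O),\qquad \operatorname{Fix}_{\varphi^O}(k)\cap O=\varnothing.\tag{5.1}$$
The number $n$ does not depend on $O$. We will choose small sets $O$ for which the second relation forces $\operatorname{Fix}_{\varphi^O}(k)$ to be small.

### Small sets meeting every orbit of a subgroup

**Lemma 5.1.** *Let $N\le G$ be infinite and almost normal. For all $m\in\mathbb N$ and $\delta>0$, there is a code $\varphi$ of cost less than $\delta$ such that every $N$-orbit in $Y_\varphi$ has at least $m$ points.*

*Proof.* Choose a finite set $L$ with $|L|>1/\delta$ that contains $m$ elements of each conjugate of $N$. Let $U$ be an open $L$-free set with $GU=X$. Let $\varphi$ be a single function with $\{\varphi>0\}=U$. Its cost is at most $1/|L|$.

Given $y\in Y_\varphi$, choose $g$ with $\varphi(gy)>0$. The points $lgy$, $l\in L$, are distinct. Hence $|Ny|=|(gNg^{-1})gy|\ge m$. ∎

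**Lemma 5.2.** *Let $Y=Y_\varphi$ with $\operatorname{cost}(\varphi)\le\delta$, or let $Y$ be a zero-dimensional $G$-space and $\delta=0$. Suppose every orbit of a subgroup $N\le G$ has at least $m$ points. Then there is an open set $O\subset Y$ with $NO=Y$ and $\operatorname{cap}(O)<\delta+3/m$.*

*Proof.* Atoms of $N$-invariant probability measures have mass at most $1/m$. By weak* compactness, there is $\rho>0$ such that all these measures give mass at most $2/m$ to every Borel set of diameter less than $\rho$.

Cover $Y$ by open sets $W_1,\dots,W_p$ of diameter less than $\rho$ with $\operatorname{cap}(\bigcup_s\partial W_s)\le\delta$. This is possible by Lemma 2.2, or by using clopen sets. Let $\theta(y)$ be the least $s$ such that $Ny$ meets $W_s$. The set
$$C=\bigcup_s\big(\overline{W_s}\cap\{\theta\ge s\}\big)$$
is closed and meets every $N$-orbit. Outside $\bigcup_s\partial W_s$, it is contained in $\bigcup_s(W_s\cap\{\theta=s\})$.

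The restriction of $\mu$ to $\{\theta=s\}$ is $N$-invariant, so
$$\mu(W_s\cap\{\theta=s\})\le\tfrac2m\,\mu\{\theta=s\}.$$
Therefore $\operatorname{cap}(C)\le\delta+2/m$. Now apply (F1). ∎

### Centralizers and normalizers

**Lemma 5.3.** *If $k\ne e$ commutes with a finite index subgroup $N_0$ of an infinite almost normal subgroup $N$, then $k$ is removable.*

*Proof.* We have $|N_0y|\ge|Ny|/[N:N_0]$ in any action. So Lemma 5.1 for $N$ and Lemma 5.2 for $N_0$ give, after pulling back, open sets $O\subset X$ of arbitrarily small capacity with $N_0O=X$.

The set $\operatorname{Fix}_{\varphi^O}(k)$ is $N_0$-invariant because $N_0$ commutes with $k$. It misses $O$ by (5.1), so it is empty. Also by (5.1), the cost of $\varphi^O$ is arbitrarily small. ∎

**Lemma 5.4.** *If every nontrivial element of an infinite almost normal subgroup $N$ is removable, then every nontrivial element of $G$ is removable.*

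*Proof.* First let $k\ne e$ normalize $N$. If its centralizer in $N$ has finite index, use Lemma 5.3.

Otherwise, for every $m$ there are distinct conjugates $k_1,\dots,k_m$ of $k$ by elements of $N$. For $i\ne j$ we have $k_i^{-1}k_j\in N\setminus\{e\}$. Choose a code of arbitrarily small cost with
$$\operatorname{cap}(\operatorname{Fix}_\varphi(k_i^{-1}k_j))<m^{-2}\qquad(i\ne j).$$
The sets $\operatorname{Fix}_\varphi(k_i)$ are translates of $\operatorname{Fix}_\varphi(k)$, and
$$\operatorname{Fix}_\varphi(k_i)\cap\operatorname{Fix}_\varphi(k_j)\subset\operatorname{Fix}_\varphi(k_i^{-1}k_j).$$
Hence, for every $\mu$,
$$m\,\mu(\operatorname{Fix}_\varphi(k))\le1+\tbinom m2m^{-2}<2.$$
So $k$ is removable.

The normalizer of $N$ has finite index in $G$, so it contains an infinite normal subgroup of $G$. Apply what we have just proved with that subgroup in place of $N$. ∎

### Case (a)

By Lemma 5.3 applied to $N'$, all nontrivial elements of $N$ are removable. Now apply Lemma 5.4. ∎

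### Case (b)

Let $N$ be the subgroup in (b), with a fixed finite symmetric generating set. Write $|\cdot|$ for word length and $B_m$ for the ball of radius $m$. A *cluster* is a finite subset of $N$ that contains $e$ and is connected in the graph joining $t$ to $st$ for each generator $s$.

**Step 1.** *For all $m_0$ and $\varepsilon>0$, the space $X$ has a castle whose shapes are clusters of size at least $m_0$ and whose remainder has capacity less than $2\varepsilon$.*

Choose $m>3m_0/\varepsilon$. Put $J=B_{2m}\setminus\{e\}$ and $\Lambda=\Lambda_0^J$. Let $\Theta\subset\Lambda^N$ consist of the configurations taking at least $m$ values on $B_m$. All orbits in $\Sigma=\bigcap_{g\in N}g\Theta$ have at least $m$ points. Lemma 5.2, with $N$ in place of $G$, gives an open set $\Omega\subset\Sigma$ with $N\Omega=\Sigma$ and capacity less than $3/m$. By compactness, we may shrink $\Omega$ to a clopen set with the same properties.

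The word distance from a point of $\Sigma$ to $\Omega$ is bounded and locally constant. Move each $\xi$ to $\Omega$ by repeatedly applying the first generator that decreases this distance. This writes $\xi=t(\xi)\,\omega(\xi)$, where $\omega(\xi)\in\Omega$ and $t:\Sigma\to N$ is locally constant.

For $\zeta\in\Omega$, the set $\{t(\xi):\omega(\xi)=\zeta\}$ is a cluster, and it depends on $\zeta$ in a locally constant way. Partitioning $\Omega$ according to this cluster gives a clopen castle with empty remainder. Discard the towers whose shapes have fewer than $m_0$ elements. The new remainder has capacity at most $3m_0/m<\varepsilon$. Let $\beta$ be given by Lemma 4.2.

Choose $\delta>0$ with $|B_m||J|\delta<\beta$, and take $\varphi$ from Lemma 5.1. Every set $B_my\subset Y_\varphi$ has at least $m$ points, because these balls grow strictly until they exhaust the orbit. By compactness, there is $\rho>0$ such that every $B_my$ contains $m$ points at mutual distance at least $\rho$.

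For $g\in J$, apply Lemma 4.1 to $g$ and $\{y:\operatorname{dist}(y,gy)\ge\rho\}$ to obtain $c_g$. Put $c=(c_g)_{g\in J}$. Unless $B_my$ meets one of the $|J|$ exceptional sets of that lemma, $c$ takes distinct values at the $m$ separated points. Hence
$$\operatorname{cap}\{y:\hat c(y)\notin\Theta\}\le|B_m||J|\delta<\beta.$$
Also, $c$ is locally constant off a closed set of capacity at most $|J|\delta<\beta$. Apply Lemma 4.2 and pull back to $X$.

Now fix $k\in N\setminus\{e\}$. Write $k_t=t^{-1}kt$, and for a cluster $T$ put
$$\mathcal F_T=\big\{\{t\in T:k_t\in H\}:H\text{ a subgroup of }N\big\}.$$

**Step 2.** *For each $\varepsilon\in(0,1)$, every sufficiently large cluster $T$ has a subset $T'$ with $|T'|\le\varepsilon|T|$ that meets each member of $\mathcal F_T$ of size at least $\varepsilon|T|$.*

Suppose $I\subset T$ is *shattered*, meaning that every subset of $I$ is the intersection of $I$ with a member of $\mathcal F_T$. Then no $k_t$ with $t\in I$ lies in the subgroup generated by the $k_{t'}$ with $t'\in I\setminus\{t\}$.

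Traverse a spanning tree of $T$ by a closed walk from $e$ of length at most $2|T|$, and order $I$ by first visit. The $2^{|I|}$ products $k_{t_1}\cdots k_{t_j}$ with $t_1<\dots<t_j$ in $I$ are distinct. Indeed, after cancelling common initial factors, an equality between two of them would express some $k_t$ in terms of the others. Moreover,
$$k_{t_1}\cdots k_{t_j}=t_1^{-1}\,k\,(t_1t_2^{-1})\,k\cdots(t_{j-1}t_j^{-1})\,k\,t_j$$
has word length at most $(2+|k|)|T|$. Therefore
$$2^{|I|}\le|B_{(2+|k|)|T|}|.$$
Subexponential growth gives $|I|=o(|T|)$, uniformly in $T$.

The Sauer–Shelah lemma [S] says that a family of subsets of $T$ shattering no set of size greater than $v$ has at most $\sum_{i\le v}\binom{|T|}{i}$ members. Thus $|\mathcal F_T|\le e^{o(|T|)}$.

Choose $\lfloor\varepsilon|T|\rfloor$ points of $T$ independently and uniformly. The probability that they miss some member of $\mathcal F_T$ of size at least $\varepsilon|T|$ is at most
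$$e^{o(|T|)}(1-\varepsilon)^{\lfloor\varepsilon|T|\rfloor}.$$
This is less than $1$ for large $|T|$, which proves Step 2.

**Step 3.** *The element $k$ is removable.*

Take a castle $(T_i,V_i)$ from Step 1, with shapes large enough for Step 2. Put $O=\bigcup_iT_i'V_i$ and $\varphi=\varphi^O$. Then $\operatorname{cap}(O)\le\varepsilon$, so $\operatorname{cost}(\varphi)\le(n+1)\varepsilon$.

For $x\in V_i$, let $H$ be the stabilizer of $\pi_\varphi(x)$ in $N$. Then
$$\{t\in T_i:tx\in\operatorname{Fix}_\varphi(k)\}=\{t\in T_i:k_t\in H\}\in\mathcal F_{T_i}.$$
By (5.1), this set misses $T_i'$. So it has fewer than $\varepsilon|T_i|$ elements. Integrating over the bases and adding the remainder gives $\operatorname{cap}(\operatorname{Fix}_\varphi(k))\le3\varepsilon$.

Thus all nontrivial elements of $N$ are removable, and Lemma 5.4 completes case (b). ∎

### Case (c)

Here $X$ is minimal. Fix $z\in X$ and $\varepsilon>0$. Choose increasing finite sets $L_j\ni e$ that exhaust $G$ and satisfy $\sum_j1/|L_j|<\varepsilon$. Choose continuous functions $\varphi_j:X\to[0,1]$ such that $\{\varphi_j>0\}$ is an $L_j$-free neighbourhood of $z$.

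The factor generated by all the $\varphi_j$ is minimal, and the image of $z$ has trivial stabilizer. So this factor is topologically free. By (c), it is essentially free for every invariant measure.

For $k\ne e$, the closed sets $\operatorname{Fix}_{(\varphi_1,\dots,\varphi_j)}(k)$ therefore decrease to a set of capacity zero. By (F1), one of them has capacity less than $\varepsilon$. The corresponding code has cost less than $\varepsilon$, so $k$ is removable. This completes the proof of Theorem B. ∎
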